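\documentclass[a4paper,reqno]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\uT}{\overline{\mathrm{T}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Balanced excited random walks and their transience}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{balanced excited random walk} takes centred steps whose law depends on how often it has already visited its current position. Benjamini, Kozma and Schapira asked in 2011 whether the walk on $\Z^3$ that moves horizontally from new sites, and vertically from old ones, is transient. We show that it is. More generally, we prove transience in every dimension $d\geq3$ whenever the step laws are finitely supported, jointly span $\R^d$, and have at most $d-1$ different, non-zero, covariance matrices. Each law may be degenerate. We also show that the range grows linearly, and that the walk escapes at the diffusive rate up to a logarithmic factor. The proofs replace the walk, observed at suitable intervals, by an \emph{imprecise Markov chain}, and use the \emph{upper transition operator} of that chain to show that the walk seldom meets its distant past.
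\end{abstract}

\maketitle

\section{Introduction}
A simple way to give a random walk a memory is to let it behave differently at sites it has seen before. In the excited random walk of Benjamini and Wilson \cite{BW}, a first visit produces a drift, and the analysis is built around that drift. When all steps are centred, the memory affects only the directions in which the walk fluctuates. It is then hard even to decide whether the walk keeps returning to its starting point.

The study of such walks was begun by Benjamini, Kozma and Schapira \cite{BKS}. Their walk $M(d_1,d_2)$ on $\Z^{d_1+d_2}$ takes a simple random walk step in the first $d_1$ coordinates on a first visit to a site, and in the other $d_2$ coordinates on later visits. They proved that $M(2,2)$ is transient, and raised the problem of proving the same for the three-dimensional walks $M(1,2)$ and $M(2,1)$. Peres, Schapira and Sousi \cite{PSS} solved it for $M(1,2)$. Camarena, Panizo and Ram\'irez \cite{CPR} allowed the two groups of coordinates to overlap, and obtained transience in dimension five and higher and in most four-dimensional cases. To the best of our knowledge, the case $M(2,1)$ has remained open. A related line of work, by Peres, Popov and Sousi \cite{PPS} and by Eldan, Nazarov and Peres \cite{ENP}, allows any adapted rule for choosing between step laws, but requires each law to span the whole space.

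Here we prove that $M(2,1)$ is transient, as part of a theorem that covers all the walks of \cite{BKS,PSS,CPR} just mentioned in dimension at least three. We use an idea from the work of De Cooman, Hermans and Quaeghebeur \cite{CHQ} on imprecise Markov chains. Suppose that the conditional law of each step of a process is only known to lie in a given set. The process may depend on its entire past, but its worst-case expectations depend on the present state alone, and are found by iterating one sublinear operator. This gives us functions on $\Z^d$ to which a maximum principle applies. We start from a very large set of step laws, and use the resulting bounds to make the set smaller.

The remainder of this Introduction defines the walks and recalls what is known for non-degenerate laws. Section~\ref{sec:imprecise} contains the estimates for imprecise Markov chains. In Section~\ref{sec:thin} we show that the visited set is thin, and in Section~\ref{sec:access} that every step law is used with positive frequency. The main result is Theorem~\ref{thm:main} in Section~\ref{sec:transience}. Examples follow in Section~\ref{sec:examples}, and open cases in the Conclusions. The proofs are collected in an appendix.

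\subsection{A short description of the walks}
Let $\mu_1,\dots,\mu_m$ be finitely supported probability mass functions on $\Z^d$ with mean zero. Let $\Gamma_i$ be the covariance matrix of $\mu_i$, and $V_i$ the linear span of its support. We assume throughout that
\[
 V_i\neq\{0\}\text{ for all $i$}\qquad\text{and}\qquad V_1+\dots+V_m=\R^d.
\]
The walk uses $\mu_i$ on its $i$-th visit to a site, and $\mu_m$ from the $m$-th visit onwards.

To be able to restart the walk, we record the visit counts in an \emph{environment}, which is a map $\eta\colon\Z^d\to\{0,1,2,\dots\}$. Given the past up to time $t$, the step $X_{t+1}-X_t$ has law $\mu_{J_t}$, where
\[
 J_t:=\min\{\eta_t(X_t)+1,m\}\qquad\text{and}\qquad\eta_{t+1}:=\eta_t+I_{\{X_t\}}.
\]
Here $I_A$ is the indicator of $A$. We call $J_t$ the \emph{type} of the step at time $t$. The pair $(X_t,\eta_t)$ is a Markov chain, with filtration $\F_t$, and $P_{x,\eta}$ and $E_{x,\eta}$ refer to the initial state $(x,\eta)$. The \emph{balanced excited random walk} proper starts from $x=0$ and $\eta=0$.

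Let $N_i(n)$ be the number of times $t<n$ with $J_t=i$. When $\eta_0=0$, $N_1(n)$ is the \emph{range}, that is, the number of different sites among $X_0,\dots,X_{n-1}$. The process $X$ is a martingale, so
\begin{equation}\label{eq:cov}
 E_{x,\eta}\bigl[(X_n-x)(X_n-x)^\top\bigr]=\sum_{i=1}^mE_{x,\eta}[N_i(n)]\,\Gamma_i.
\end{equation}

We write $|\cdot|$ for Euclidean norm and for cardinality, $\|\cdot\|$ for operator norm, and $B(x,r):=\{y\in\Z^d\colon|y-x|\leq r\}$. The integer $b\geq1$ bounds the length of all steps. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $\mu_1,\dots,\mu_m$ and may change from line to line, and `large' means larger than such a constant. Since no $\Gamma_i$ vanishes, $|X_t-X_0|^2-ct$ is a submartingale for some $c$.

\subsection{The trace condition for non-degenerate laws}
A positive definite matrix $\Gamma$ satisfies the \emph{trace condition} if $\tr\Gamma>2\|\Gamma\|$. This makes a small negative power of the distance to the origin superharmonic for the corresponding diffusion. The following result, the case $k=2$ of the balancing theorem in \cite{ENP}, says when it can be arranged for several matrices at once.

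\begin{theorem}[Eldan, Nazarov and Peres]\label{thm:ENP}
Let $d\geq3$, and consider at most $d-1$ positive definite $d\times d$ matrices $G_j$. There is a matrix $U$ such that $\tr(UG_jU^\top)>2\|UG_jU^\top\|$ for all $j$.
\end{theorem}

As the inequalities are strict, $U$ can be taken invertible. For two matrices the result goes back to \cite{PPS} and is elementary. Reduce them to the identity and $\diag(a_1,\dots,a_d)$ with $a_1\geq\dots\geq a_d$, and then apply $\diag(\sqrt{a_2/a_1},1,1,0,\dots,0)$.

It follows that any adapted choice between $d-1$ centred, finitely supported laws, each spanning $\R^d$, gives a transient walk \cite{PPS,ENP}. For degenerate laws this is false: a rule that always picks the vertical law of $M(2,1)$ is recurrent. We therefore have to exploit the particular rule that our walks follow.

\section{Towards imprecise Markov chains}\label{sec:imprecise}
By a \emph{credal set} $\Q$ we mean a non-empty closed convex set of probability mass functions on a finite subset of $\Z^d$, which we regard as candidate laws for a step. As in \cite{CHQ}, it determines an imprecise Markov chain with \emph{upper transition operator}
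\[
 \uT u(x):=\max_{q\in\Q}\sum_yq(y)u(x+y).
\]
A process $Y$ in $\Z^d$, adapted to a filtration $\mathcal G_k$, is \emph{compatible} with $\Q$ up to a stopping time $\sigma$ if, on $\{k<\sigma\}$, the law of $Y_{k+1}-Y_k$ given $\mathcal G_k$ belongs to $\Q$. When $\sigma=\infty$ we just call it compatible. We need the backwards recursion of \cite[Section~3]{CHQ} in the following form.

\begin{proposition}[Comparison]\label{prop:comparison}
Let $Y$ be compatible with $\Q$ up to $\sigma$, and suppose that $u\geq f+\uT u$ on $D\subseteq\Z^d$. Let $\tau$ be the minimum of $\sigma$, the exit time from $D$, and a fixed integer. Then
\[
 E\Bigl[u(Y_\tau)+\sum_{k<\tau}f(Y_k)\Bigm|\mathcal G_0\Bigr]\leq u(Y_0).
\]
\end{proposition}

We use two kinds of credal set. For a subspace $W\neq\{0\}$, $\beta\geq1$ and $0<\kappa\leq1$, let $\Q(W,\beta,\kappa)$ consist of the centred mass functions $q$ on $W\cap B(0,\beta)$ with $\sum_yq(y)(v\cdot y)^2\geq\kappa$ for all unit vectors $v\in W$. Put
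\[
 \delta:=\frac1{4d}.
\]

\begin{proposition}[Occupation Bound]\label{prop:occupation}
Let $Y$ start at $x$ and be compatible with $\Q(W,\beta,\kappa)$. Let $L\geq1$, and let $S\subseteq(x+W)\cap\Z^d$ satisfy $|S\cap B(x,r)|\leq Lr^{\dim W-1}$ for all $r\geq1$. Then for all $N\geq1$,
\[
 E\,\bigl|\{k<N\colon Y_k\in S\}\bigr|\leq9\kappa^{-1}\beta^3LN^{1-\delta}.
\]
\end{proposition}

This is a discrete estimate of Krylov's type \cite{Krylov}. We prove it by applying the contact set argument of Alexandrov, Bakelman and Pucci, in the discrete form known from Lawler \cite{Lawler} and Kuo and Trudinger \cite{KT}, to an upper expectation. What matters is that the exponent $\delta$ does not depend on $\beta$ or $\kappa$. The bound is therefore useful even for very large credal sets.

The second kind of credal set is much smaller, and for it we use the Lyapunov function of \cite{PPS}.

\begin{proposition}[Return Bound]\label{prop:return}
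Let $d\geq3$, and let $\mathcal C$ be the convex hull of at most $d-1$ positive definite matrices. There are $\alpha\in(0,1]$ and $C$, depending only on $\mathcal C$ and $b$, with the following property. Let $s\geq1$, and let $Y$ be compatible up to $\sigma$ with the set of centred mass functions on $B(0,bs)$ whose covariance lies in $s\mathcal C$. If $Cs^2\leq r<|Y_0|$, then
\[
 P\bigl(|Y_k|\leq r\text{ for some }k\leq\sigma\bigm|\mathcal G_0\bigr)\leq C(r/|Y_0|)^\alpha.
\]
\end{proposition}

\section{Thin environments}\label{sec:thin}
From here on, we assume that
\begin{equation}\label{eq:H}
 d\geq3\text{ and there are at most $d-1$ different matrices among }\Gamma_1,\dots,\Gamma_m.\tag{H}
\end{equation}
Add $\epsilon$ times the identity to each $\Gamma_i$, apply Theorem~\ref{thm:ENP}, normalise so that $\|U\|=1$, and let $\epsilon\to0$ along a subsequence. This yields a matrix $\pi$, possibly singular, with
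\begin{equation}\label{eq:pi}
 \|\pi\|=1\qquad\text{and}\qquad\tr(\pi\Gamma_i\pi^\top)\geq2\|\pi\Gamma_i\pi^\top\|\text{ for all $i$}.
\end{equation}
Informally, $\pi X$ is no more recurrent than a planar random walk. We call the cosets of $\ker\pi$ \emph{fibres}. We call a type $i$, and any step of that type, \emph{active} if $V_i\not\subseteq\ker\pi$. Since the $V_i$ span $\R^d$, there is an active type; we fix one and denote it by $*$. A matrix of rank one cannot satisfy the inequality in~\eqref{eq:pi}, so every one-dimensional $V_i$ lies in $\ker\pi$.

Let $\W$ be the finite family of all sums of some of the $V_i$, including $\{0\}$ and $\R^d$. Let $A_i(\eta):=\{x\colon\eta(x)\geq i\}$ for $1\leq i\leq m$. A site can join $A_i(\eta_t)$ only when a step of type $i$ is taken from it.

\begin{definition}[Thinness]
An environment $\eta$ is \emph{$L$-thin} if for all $x\in\Z^d$ and $r\geq1$:
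\begin{enumerate}
\item[(T1)] $|A_1(\eta)\cap B(x,r)|\leq Lr^2$;
\item[(T2)] $|A_i(\eta)\cap B(x,r)\cap(x+W)|\leq Lr$ whenever $W\in\W$ and $V_i\not\subseteq W$;
\item[(T3)] $|A_*(\eta)\cap(x+\ker\pi)|\leq L$.
\end{enumerate}
\end{definition}

If $\eta$ is $L$-thin, then so is every $\eta'\leq\eta$. Thinness is useful because away from $A_i(\eta)$, a step of type $i$ is always within reach.

\begin{proposition}\label{prop:loop}
There are an integer $\ell$ and a constant $c$ such that $P_{x,\eta}(N_i(\ell)\geq1)\geq c$ for all $i$, all $\eta$, and all $x$ outside
\[
 \hat A_i(\eta):=\{y\in\Z^d\colon\dist(y,A_i(\eta))\leq b\ell\}.
\]
\end{proposition}

The set $\hat A_i(\eta)$ is a union of boundedly many lattice translates of $A_i(\eta)$. It therefore inherits each of the bounds (T1)--(T3), with $CL$ in place of $L$.

The next result says that a thin environment stays fairly thin. It also says that far from the initially visited sites, the value of $L$ is forgotten.

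\begin{proposition}[Persistence]\label{prop:persistence}
Let $n$ be large, $\lambda:=\log n$, $1\leq L\leq n$, and let $R$ be an integer with $\lambda^9\leq R\leq n$. Start the walk anywhere, in an $L$-thin environment $\eta_0$. With probability at least $1-n^{-2}$, both of the following hold:
\begin{enumerate}
\item[(i)] $\eta_n$ is $(L+\lambda^4)^8$-thin;
\item[(ii)] $\eta_nI_{B(x,R)}$ is $\lambda^{32}$-thin for every $x\in\Z^d$ with $\dist(x,A_1(\eta_0))>8R$.
\end{enumerate}
\end{proposition}

\section{Accessibility of the step types}\label{sec:access}
In a thin environment the walk cannot remain for long in a coset of a proper subspace. This provides a first imprecise Markov chain. Passing to longer steps to recover ellipticity is a device also used by Berger and Deuschel \cite{BD}, for walks in balanced random environments.

\begin{proposition}\label{prop:elliptic}
There are constants $\kappa$ and $C$ such that for every $L\geq2$ there is an integer $1\leq s\leq L^C$ with the following property. For any initial state there is a process $Y$, with steps of length at most $b$, that agrees with $X$ up to the first time that $\eta_t$ is not $L$-thin, and for which $(Y_{ks})_{k\geq0}$ is compatible with $\Q(\R^d,bs,\kappa)$.
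\end{proposition}

This credal set is far too large to give transience. But by the Occupation Bound, it does force the walk to spend most of its time far from the sites that were visited initially. There, by Proposition~\ref{prop:persistence}(ii), the walk sees a much thinner environment, and the argument can be repeated on a shorter time scale. The losses on the successive scales are summable, which leads to our central estimate.

\begin{theorem}[Positive Frequencies]\label{thm:frequency}
There are positive constants $\gamma$, $c_0$ and $n_0$ such that
\[
 E_{x,\eta}[N_i(n)]\geq c_0n
\]
for all $n\geq n_0$, all types $i$, all $x\in\Z^d$ and all $n^\gamma$-thin environments $\eta$.
\end{theorem}

\section{Transience for balanced excited random walks}\label{sec:transience}
By Theorem~\ref{thm:frequency} and Eq.~\eqref{eq:cov}, the walk observed at polylogarithmic intervals is compatible with a credal set to which the Return Bound applies.

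\begin{theorem}[Transience Theorem]\label{thm:main}
Consider a balanced excited random walk that satisfies~\eqref{eq:H}. There are positive constants $c$ and $C$ such that:
\begin{enumerate}
\item[(i)] almost surely, $N_i(n)\geq cn$ for every type $i$ and all sufficiently large $n$, so in particular the range grows linearly;
\item[(ii)] for all $n\geq1$ and $n^{-1/4}\leq\epsilon\leq1$,
\[
 P\Bigl(\min_{n\leq t\leq2n}|X_t|\leq\epsilon\sqrt n\Bigr)\leq C\epsilon^c;
\]
\item[(iii)] almost surely, $|X_n|\geq\sqrt n/(\log n)^C$ for all sufficiently large $n$.
\end{enumerate}
In particular, the walk is transient.
\end{theorem}

We now relate this theorem to earlier results. With two step laws, Condition~\eqref{eq:H} says only that $d\geq3$. So \emph{every walk that uses one non-trivial, centred, finitely supported law on first visits and another on later visits is transient, as soon as the two laws together span $\R^d$ with $d\geq3$}. Planar simple random walk shows that the dimension cannot be lowered. Peres, Popov and Sousi \cite{PPS} obtain this conclusion when each of the two laws spans $\R^d$. Their result and that of \cite{ENP} allow arbitrary adapted rules, so they are not contained in ours.

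The proofs for $M(2,2)$ in \cite{BKS} and for $M(1,2)$ in \cite{PSS} use a pair of coordinates that performs a time-changed planar simple random walk. That walk gives lower bounds on the range that fall short of linear by a power of $\log n$. Our matrix $\pi$ plays the part of this pair of coordinates, and Condition~(T3) corresponds to the bound on planar local times in \cite{BKS}. For $M(1,2)$, the logarithmic loss is absorbed in \cite{PSS} by a dispersion estimate for martingales. Theorem~\ref{thm:frequency} removes the loss altogether. This is what lets us treat $M(2,1)$, and it gives the linear range and the rate of escape for $M(1,2)$ and $M(2,2)$ as well. By the Azuma--Hoeffding inequality, the rate in (iii) is optimal up to a power of $\log n$.

\section{Examples}\label{sec:examples}

\begin{example}[The walk $M(2,1)$]
Here $\Gamma_1=\diag(\frac12,\frac12,0)$ and $\Gamma_2=\diag(0,0,1)$. We can take $\pi=\diag(1,1,0)$, and (T3) says that each vertical line holds at most $L$ visited sites. Some such condition is needed in Theorem~\ref{thm:frequency}, because the walk never leaves a vertical line that has been visited in its entirety. In a thin environment, the covariance per step over a long block is $\diag(a/2,a/2,1-a)$ with $c_0\leq a\leq1-c_0$. The single matrix $U=\diag(1,1,\sqrt{c_0/2})$ produces the trace condition for all these values of $a$. The three-dimensional problem of \cite{BKS} is thereby settled for both walks, $M(1,2)$ and $M(2,1)$.~$\blacklozenge$
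\end{example}

\begin{example}[Overlapping coordinates]
Let $1\leq d_1,d_2\leq d$ with $d_1+d_2\geq d$. The walk of \cite{CPR} moves in the first $d_1$ coordinates on first visits, and in the last $d_2$ on later ones. It is transient for all $d\geq3$ and all such $d_1,d_2$. The same holds if the first law is used on the first $k$ visits to each site, for any fixed $k$, since there are still at most two covariance matrices.~$\blacklozenge$
\end{example}

\begin{example}[Several groups of coordinates]
Split $d\geq3$ coordinates into groups of sizes $d_1,\dots,d_m$, and let $\mu_i$ be a simple random walk step in the $i$-th group. The resulting walk $M(d_1,\dots,d_m)$ is transient as soon as some $d_i\geq2$, because then $m\leq d-1$.~$\blacklozenge$
\end{example}

\section{Conclusions}
We have proved transience without identifying the frequencies with which the step laws are used. It was enough to confine them to a set on which the worst case is still transient.

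Three questions are left open. First, we have not shown that $N_i(n)/n$ converges. Convergence to a constant would give an invariance principle. Second, Condition~\eqref{eq:H} excludes $M(1,\dots,1)$, and in particular $M(1,1,1)$. Since $d$ non-degenerate laws can generate a recurrent walk under a suitable adapted rule \cite{PPS}, positive frequencies alone will not decide that case. Third, we say nothing about the planar walk $M(1,1)$, which is conjectured in \cite{BKS} to be recurrent, and whose range is known to be sublinear \cite{AHR}.

\appendix
\section{Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
On $\{k<\tau\}$ we have $E[u(Y_{k+1})\mid\mathcal G_k]\leq\uT u(Y_k)\leq u(Y_k)-f(Y_k)$. Sum over $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:occupation}]
Let $w:=\dim W$ and $R:=\beta N^{(1+\delta)/2}$. Put $D:=B(x,R)\cap(x+W)$ and $D^+:=B(x,R+\beta)\cap(x+W)$. Define
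\[
 u_0:=0\qquad\text{and}\qquad u_{k+1}:=I_D\,(I_S+\uT u_k).
\]
The $u_k$ increase with $k$, because $\uT$ is monotone. The function $h(z):=((R+\beta)^2-|z-x|^2)/\kappa$ is non-negative on $D^+$ and satisfies $h\geq1+\uT h$ on $D$. Hence $u_k\leq h$ on $D^+$, by induction. So $u_k$ converges to some $u\geq0$ that vanishes outside $D$ and satisfies $u=I_S+\uT u$ on $D$. By Proposition~\ref{prop:comparison}, the expected number of visits of $Y$ to $S$ before it leaves $D$ is at most $u^*:=\max u$.

To bound $u^*$, consider any $\xi\in W$ with $|\xi|<u^*/(2R+2\beta)$. The function $z\mapsto u(z)-\xi\cdot(z-x)$ exceeds $u^*/2$ somewhere on $D$, and is less than $u^*/2$ on $D^+\setminus D$. Its maximum over $D^+$ is therefore attained in $D$. Let $\Xi_z$ be the set of those $\xi$ for which it is attained at $z\in D$.

Fix $z\in D$, and a mass function $q$ that attains the maximum in $\uT u(z)$. For $\xi\in\Xi_z$, the function $g_\xi(y):=u(z)+\xi\cdot y-u(z+y)$ is non-negative on the support of $q$. As $q$ is centred, $\sum_yq(y)g_\xi(y)=I_S(z)$. For $\xi,\xi'\in\Xi_z$ we have $g_\xi(y)-g_{\xi'}(y)=(\xi-\xi')\cdot y$, and so
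\[
 \frac\kappa\beta|\xi-\xi'|\leq\sum_yq(y)\,|(\xi-\xi')\cdot y|\leq2I_S(z).
\]
The first inequality uses the variance bound and $|y|\leq\beta$. Thus $\Xi_z$ has at most one point if $z\notin S$, and lies in a ball of radius $2\beta/\kappa$ otherwise. The sets $\Xi_z$ cover an open ball in $W$ of radius $u^*/(2R+2\beta)$. Comparing $w$-dimensional volumes gives
\[
 u^*\leq4\kappa^{-1}\beta(R+\beta)|S\cap D|^{1/w}
 \leq8\kappa^{-1}\beta LR^{2-1/d}
 \leq8\kappa^{-1}\beta^3LN^{1-\delta},
\]
since $\frac12(1+\delta)(2-4\delta)\leq1-\delta$. Finally, by Doob's inequality, $Y$ leaves $D$ within $N$ steps with probability at most $N\beta^2/R^2=N^{-\delta}$. That event contributes at most $N^{1-\delta}$ further visits in expectation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:return}]
By Theorem~\ref{thm:ENP}, there are an invertible $U$ and $\alpha\in(0,1]$ such that $\tr(UGU^\top)\geq(2+2\alpha)\|UGU^\top\|$ for the generators $G$ of $\mathcal C$. By convexity of the norm, this holds for all $G\in\mathcal C$. For positive definite $H$,
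\[
 \tr\bigl(H\nabla^2|z|^{-\alpha}\bigr)\leq\alpha|z|^{-\alpha-2}\bigl((2+\alpha)\|H\|-\tr H\bigr).
\]
Let $u(z):=|Uz|^{-\alpha}$ for $z\neq0$, and $u(0):=0$. For $|z|\geq2bs$, Taylor's formula gives
\[
 \uT u(z)\leq u(z)-cs|z|^{-\alpha-2}+Cs^3|z|^{-\alpha-3}.
\]
So if $r$ is at least a large enough multiple of $s^2$, then $r\geq2bs$ and $\uT u\leq u$ on $D:=\{z\colon|z|>r\}$. When $Y$ leaves $D$, it lands on a non-zero point, where $u\geq cr^{-\alpha}$. Apply Proposition~\ref{prop:comparison} with $f=0$, and let the fixed integer tend to infinity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loop}]
The origin is a convex combination of the support points of $\mu_j$. These are lattice points, so the weights can be chosen rational. Hence there is a non-empty finite sequence of support points of $\mu_j$ with sum zero. Fix one such sequence for each $j$.

Suppose that for each $j$, the successive steps of type $j$ run cyclically through the $j$-th sequence. Then $X_t-x$ is a sum of $m$ partial sums, one from each sequence, so it stays in a fixed finite set $F$. Let $\ell:=m|F|$. The first $\ell$ steps follow this prescription with probability at least $p^\ell$, where $p$ is the smallest positive mass of any $\mu_j$. On that event, some site $y\in B(x,b\ell)$ is occupied at least $m$ times before time $\ell$. As $x\notin\hat A_i(\eta)$, we have $\eta(y)\leq i-1$. At one of these visits the count at $y$ therefore equals $i-1$, and the step has type $i$.
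\end{proof}

The proof of Proposition~\ref{prop:persistence} needs three lemmas. The first is a standard form of Khas'minskii's lemma.

\begin{lemma}\label{lem:tail}
Let $Z_0,\dots,Z_{n-1}$ be adapted and $\{0,1\}$-valued, and let $K\geq1$. Suppose that $E[\sum_{t=u}^{n-1}Z_t\mid\F_u]\leq K$ for all $u$. Then $P(\sum_tZ_t\geq4Kj)\leq2^{-j}$ for all integers $j\geq1$.
\end{lemma}

\begin{proof}
The hypothesis extends to stopping times $u$. Let $\tau_j$ be the first $u$ with $\sum_{t<u}Z_t=2\lceil K\rceil j$. By Markov's inequality, $P(\tau_{j+1}<\infty\mid\F_{\tau_j})\leq\frac12$ on $\{\tau_j<\infty\}$. Now use $2\lceil K\rceil\leq4K$.
\end{proof}

When the hypothesis of this lemma holds, we say that the count $\sum_tZ_t$ has \emph{potential} at most $K$.

\begin{lemma}\label{lem:few}
For any initial state, $y\in\Z^d$, $r\geq1$ and $n\geq2$,
\[
 E\,\bigl|\{t<n\colon J_t\text{ is active and }|\pi(X_t-y)|\leq r\}\bigr|\leq Cr^2\log n.
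\]
\end{lemma}

\begin{proof}
By increasing $C$, we may assume that $r$ is large. Put $\rho(z):=(r^2+|z|^2)^{1/2}$, $g(\rho):=\log\rho+\rho^{-1/2}$ and $f(z):=g(\rho(z))$. We follow $f(z_t)$, where $z_t:=\pi(X_t-y)$. Steps that are not active leave $z_t$ unchanged.

For an active type $i$, let $H:=\pi\Gamma_i\pi^\top\neq0$ and $\theta:=z^\top Hz/(\rho^2\tr H)$. By~\eqref{eq:pi}, $\frac12-\theta\geq r^2/(2\rho^2)$. Also, $g'/\rho+g''=\frac14\rho^{-5/2}$ and $g'/\rho-g''\geq\frac12\rho^{-2}$. Hence
\[
 \frac{\tr(H\nabla^2f)}{\tr H}
 =\frac12\Bigl(\frac{g'}\rho+g''\Bigr)+\Bigl(\frac12-\theta\Bigr)\Bigl(\frac{g'}\rho-g''\Bigr)
 \geq\frac1{8\rho^{5/2}}+\frac{r^2}{4\rho^4}.
\]
The third-order remainder in Taylor's formula is at most $C\rho^{-3}$. Since $\rho\geq r$ is large, the first term on the right absorbs it. So $f(z_t)$ is a submartingale, and its drift is at least $c/r^2$ at every step that we are counting. On the other hand, $\rho(z_n)\leq\rho(z_0)+bn$, whence $f(z_n)-f(z_0)\leq\log(1+bn)+1$. Taking expectations completes the proof.
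\end{proof}

\begin{lemma}\label{lem:many}
For every $\Lambda\geq1$ there is an integer $s\leq C\Lambda^2$ with the following property. If each fibre contains at most $\Lambda$ points of $A_*(\eta)\cap B(x,bs)$, then with $P_{x,\eta}$-probability at least $c$ there is an active step before time $s$.
\end{lemma}

\begin{proof}
The first $s$ steps only involve the environment in $B(x,bs)$, so we may assume that each fibre contains at most $\Lambda$ points of $A_*(\eta)$. Then $S:=\hat A_*(\eta)\cap(x+\ker\pi)$ has at most $C\Lambda$ points.

Let $\tau$ be the first time that $J_t$ is active or $X_t\notin S$. Erasing loops from the path shows that $|X_t-x|\leq b|S|$ for $t\leq\tau$. Since $|X_t-x|^2-ct$ is a submartingale, $E\tau\leq C\Lambda^2$. So $P(\tau\leq s_0)\geq\frac12$ for an integer $s_0\leq C\Lambda^2$ that does not depend on $x$ or $\eta$.

No step before $\tau$ is active, so $X_\tau\in x+\ker\pi$ and $A_*(\eta_\tau)=A_*(\eta)$. Thus either $J_\tau$ is active, or $X_\tau\notin\hat A_*(\eta_\tau)$ and Proposition~\ref{prop:loop} applies at time $\tau$. Take $s:=s_0+\ell$.
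\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:persistence}]
Let $y$ range over $B(X_0,bn)$, and $r$ over the integers in $[b,2bn]$. We bound the potentials of three families of counts.

\emph{Fibres.} Let $G(y)$ be the number of active steps taken from $y+\ker\pi$ before time $n$. By Lemma~\ref{lem:few} and the Markov property, it has potential at most $C\lambda$. Let $\zeta$ be the first time $t$ such that more than $\lambda^4$ active steps have been taken from a single fibre before time $t$. For $t<\zeta$, each fibre contains at most $\lambda^4$ points of $A_*(\eta_t)\setminus A_*(\eta_0)$.

\emph{Balls.} Let $H(y,r)$ be the number of $t<n\wedge\zeta$ with $X_t\in B(y,3r)$. Call $(y,r)$ \emph{clean} if $\dist(y,A_1(\eta_0))>3r+R$. Put $\Lambda:=\lambda^4$ if $(y,r)$ is clean, and $\Lambda:=L+\lambda^4$ otherwise, and take $s$ from Lemma~\ref{lem:many}.

The hypothesis of that lemma holds for $(X_t,\eta_t)$ at every time $t$ counted by $H(y,r)$. In the clean case, this is because $bs\leq C\lambda^8\leq R$, so that $\eta_0$ vanishes on $B(X_t,bs)$. In the other case it follows from (T3) for $\eta_0$. So with conditional probability at least $c$, there is an active step in the time interval $[t,t+s)$, necessarily taken from $B(y,3r+bs)$. Each active step belongs to at most $s$ such intervals. By Lemma~\ref{lem:few}, $H(y,r)$ therefore has potential at most
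\[
 Cs(3r+bs)^2\log(n+s)\leq C\Lambda^6\lambda r^2\leq\Lambda^7r^2.
\]

\emph{Slices.} Let $W\in\W$ and $V_i\not\subseteq W$. Let $K(y,r)$ be the number of $t<n\wedge\zeta$ with $J_t=i$ and $X_t\in B(y,r)\cap(y+W)$. We argue as in Tanaka's formula. Fix a unit vector $v\perp W$ with $\Gamma_iv\neq0$. Fix a smooth $\chi\colon\R^d\to[0,1]$ with $\chi(z)=1$ for $|z|\leq2$ and $\chi(z)=0$ for $|z|\geq3$. The function
\[
 h(z):=\chi\bigl((z-y)/r\bigr)\,v\cdot(z-y)
\]
satisfies $|h|\leq3r$ and $\|\nabla^2h\|\leq C/r$. By Jensen's inequality and Taylor's formula, the drift of $|h(X_t)|$ is always at least $-C/r$. It is non-negative when $X_t\notin B(y,3r)$, because then $h(X_t)=0$. At a time counted by $K(y,r)$ we have $h(X_t)=0$ and $X_{t+1}\in B(y,2r)$, so the drift equals $\sum_z\mu_i(z)|v\cdot z|\geq c$. Summing the drifts from any time $u$ up to $n\wedge\zeta$, we find that $K(y,r)$ has potential at most
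\[
 C\bigl(r+r^{-1}\Lambda^7r^2\bigr)\leq C\Lambda^7r.
\]

\emph{Conclusion.} There are at most $Cn^{d+1}$ counts. Apply Lemma~\ref{lem:tail} to each, with $j=\lceil\lambda^2\rceil$. Outside an event of probability at most $Cn^{d+1}2^{-\lambda^2}\leq n^{-2}$, we get
\begin{equation}\label{eq:counts}
 G(y)\leq C\lambda^3\leq\lambda^4,\qquad H(y,r)\leq C\lambda^2\Lambda^7r^2,\qquad K(y,r)\leq C\lambda^2\Lambda^7r
\end{equation}
for all of them. In particular $\zeta>n$, and (T3) holds in both (i) and (ii).

Now consider a set occurring in (T1) or (T2) for $\eta_n$, with radius $\rho\geq1$, and remove the points that already belonged to it for $\eta_0$. If anything remains, choose a remaining point $y$. All remaining points lie in $B(X_0,bn)$, so they lie in $B(y,r)$ for some integer $r\in[b,2bn]$ with $r\leq3b\rho$. Each of them contributes to $H(y,r)$ in the case of (T1), and to $K(y,r)$ in the case of (T2). Since $L+C\lambda^2(L+\lambda^4)^7\leq(L+\lambda^4)^8$, the bounds~\eqref{eq:counts} prove (i).

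For (ii), all points under consideration lie in $B(x,R)$, where $\eta_0$ vanishes. We can then take $r\leq2R$, and $(y,r)$ is clean because $\dist(y,A_1(\eta_0))>7R$. So~\eqref{eq:counts} applies with $\Lambda=\lambda^4$, and $C\lambda^2\Lambda^7\leq\lambda^{32}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:elliptic}]
For $W\in\W$, define the stopping time
\[
 \tau_W:=\inf\{t\geq0\colon V_{J_t}\not\subseteq W\text{ or $\eta_t$ is not $L$-thin}\}.
\]
For $W\neq\{0\}$, let $\nu_W$ be the average of those $\mu_i$ for which $V_i\subseteq W$. Let $Y^W$ agree with $X$ up to time $\tau_W$, and take independent steps with law $\nu_W$ from then on; we include these steps in the filtration. It is a martingale in $X_0+W$. We prove the following statements by induction on $\dim W$. In both, $s$ depends only on $W$ and $L$, and the initial state is arbitrary.
\begin{enumerate}
\item[(a)] If $W\neq\{0\}$, then $(Y^W_{ks})_k$ is compatible with $\Q(W,bs,c)$ for some $s\leq L^C$.
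\item[(b)] If $W\neq\R^d$, then $P(\tau_W<s)\geq c$ for some $s\leq L^C$.
\end{enumerate}
The proposition is (a) for $W=\R^d$. Statement (b) holds for $W=\{0\}$, because then $\tau_W=0$.

\emph{Statement (b) for all smaller subspaces implies (a) for $W$.} Let $s$ be the largest of the integers given by (b) for the members of $\W$ strictly contained in $W$. By compactness, there is a $c_1>0$ such that $\max_{i\in I}v^\top\Gamma_iv\geq c_1$ for all unit $v\in W$ and all index sets $I$ with $\sum_{i\in I}V_i=W$. Fix a unit $v\in W$. Then $\nu_W$ has variance at least $c_1/m$ in the direction $v$. Moreover, the sum $W'$ of those $V_i\subseteq W$ with $v^\top\Gamma_iv<c_1$ is strictly contained in $W$.

We must bound the conditional variance of $v\cdot(Y^W_{(k+1)s}-Y^W_{ks})$ from below. If $\tau_W\leq ks$, it is at least $c_1/m$. Otherwise the Markov property lets us assume that $k=0$. We have $\tau_{W'}\leq\tau_W$. The step of $Y^W$ at time $\tau_{W'}$ therefore has either the law $\nu_W$, or a law $\mu_i$ with $V_i\subseteq W$ and $V_i\not\subseteq W'$. In both cases its variance in the direction $v$ is at least $c_1/m$. Martingale increments are orthogonal, so the variance over the block is at least $P(\tau_{W'}<s)c_1/m\geq c$.

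\emph{Statement (a) for $W\neq\R^d$ implies (b) for $W$.} We may assume that $\eta_0$ is $L$-thin, as otherwise $\tau_W=0$. If $\dim W\geq2$, choose any $i$ with $V_i\not\subseteq W$. If $\dim W=1$, then $W\subseteq\ker\pi$ and we choose $i=*$, so again $V_i\not\subseteq W$. By (T2) and (T3) respectively, the set $S:=\hat A_i(\eta_0)\cap(X_0+W)$ satisfies
\[
 |S\cap B(X_0,r)|\leq CLr^{\dim W-1}\quad\text{for all }r\geq1.
\]
Take $s$ from (a). By Proposition~\ref{prop:occupation}, the expected number of $k<N$ with $Y^W_{ks}\in S$ is at most $Cs^3LN^{1-\delta}$. This is at most $N/2$ for a suitable $N\leq L^C$. So with probability at least $\frac12$, there is a first multiple $t<Ns$ of $s$ with $Y^W_t\notin S$.

If $\tau_W>t$, then $X_t=Y^W_t$ and no step of type $i$ has yet been taken, so $X_t\notin\hat A_i(\eta_t)$. By Proposition~\ref{prop:loop}, a step of type $i$ then occurs before time $t+\ell$ with conditional probability at least $c$. Hence $P(\tau_W<Ns+\ell)\geq c/2$.

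As $\W$ is finite, the constants can be chosen independently of $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frequency}]
Let $0<\gamma\leq\delta/4$, to be chosen below. The constants $C$ will not depend on $\gamma$, but the meaning of `large' may. Fix $i$, and define
\[
 \phi(n):=\inf\bigl\{E_{x,\eta}[N_i(n)]/n\colon x\in\Z^d\text{ and $\eta$ is $n^\gamma$-thin}\bigr\}.
\]
Let $n$ be large, and start the walk at $x$ in an $n^\gamma$-thin environment $\eta$. Put $A:=A_1(\eta)$, $n':=\lfloor n^\gamma\rfloor$ and $R:=bn'$. Let $\Omega$ be the event in Proposition~\ref{prop:persistence}, for this $R$ and $L=n^\gamma$. Call a time $t$ \emph{close} if $\dist(X_t,A)\leq8R$.

\emph{Few times are close.} On $\Omega$, the environment is $n^{9\gamma}$-thin up to time $n$. Take $Y$ and $s\leq n^{C\gamma}$ from Proposition~\ref{prop:elliptic}, with $L=n^{9\gamma}$. On $\Omega$, if $t<n$ is close and $k=\lfloor t/s\rfloor$, then $Y_{ks}$ belongs to
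\[
 S:=\{z\in\Z^d\colon\dist(z,A)\leq8R+bs\}.
\]
This set is a union of at most $n^{C\gamma}$ lattice translates of $A$. By (T1), and because $d\geq3$, we have $|S\cap B(x,r)|\leq n^{C\gamma}r^2\leq n^{C\gamma}r^{d-1}$ for $r\geq1$. Each $k$ corresponds to $s$ times $t$, and $P(\Omega^c)\leq n^{-2}$. Proposition~\ref{prop:occupation} with $N=n$ therefore bounds the expected number of close times $t<n$ by $n^{1-\delta+C\gamma}$. We now fix $\gamma$ so small that
\begin{equation}\label{eq:close}
 E\,\bigl|\{t<n\colon t\text{ is close}\}\bigr|\leq n^{1-3\delta/4}.
\end{equation}

\emph{A crude bound.} By~\eqref{eq:close}, with probability at least $\frac12$ there is a first time $t<n/2$ that is not close. Either a step of type $i$ has been taken by then, or $A_i(\eta_t)\subseteq A$. In the latter case Proposition~\ref{prop:loop} applies at time $t$, since $8R\geq b\ell$. Hence
\begin{equation}\label{eq:crude}
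 \phi(n)\geq c/n\quad\text{for large $n$}.
\end{equation}

\emph{A recursion.} Consider the $\lfloor n/n'\rfloor$ consecutive blocks of $n'$ steps. Call the block starting at time $t$ \emph{good} if $\eta_tI_{B(X_t,R)}$ is $(n')^\gamma$-thin. This event is $\F_t$-measurable. During the block, the walk only sees the environment in $B(X_t,R)$. So the conditional expected number of steps of type $i$ in a good block is at least $n'\phi(n')$.

For large $n$ we have $(\log n)^{32}\leq(n')^\gamma$. On $\Omega$, a block is therefore good unless it starts at a close time, by Proposition~\ref{prop:persistence}(ii). By~\eqref{eq:close}, the expected number of blocks that are not good is at most $2n^{1-3\delta/4}$. It follows that
\[
 E_{x,\eta}[N_i(n)]\geq\phi(n')\bigl(n-n'-2n'n^{1-3\delta/4}\bigr).
\]
Since $n'\leq n^{\delta/4}$, we obtain
\begin{equation}\label{eq:recursion}
 \phi(n)\geq\bigl(1-3n^{-\delta/2}\bigr)\,\phi(\lfloor n^\gamma\rfloor)\quad\text{for large $n$}.
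\end{equation}

Choose an integer $n_0$ such that for all $n\geq n_0$, both \eqref{eq:crude} and~\eqref{eq:recursion} hold, $n^\gamma\leq n/2$, and $3n^{-\delta/2}\leq\frac12$. Starting from any $n\geq n_0$, iterate $n\mapsto\lfloor n^\gamma\rfloor$, and stop at the last term that is at least $n_0$. That term is less than $n_0^{1/\gamma}$, and each term is at least twice the next. So
\[
 \phi(n)\geq cn_0^{-1/\gamma}\prod_{k\geq0}\bigl(1-3(2^kn_0)^{-\delta/2}\bigr)=:c_0>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large and that $c_0<1/m$. Put $s:=\lceil(\log2n)^{33/\gamma}\rceil$ and $N:=\lfloor n/s\rfloor$. Let $\sigma$ be the first $k$ for which $\eta_{ks}$ is not $s^\gamma$-thin. The zero environment is $1$-thin, so Proposition~\ref{prop:persistence}(i) gives
\begin{equation}\label{eq:sigma}
 P(\sigma s\leq2n)\leq n^{-2}.
\end{equation}
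Define $a_{i,k}:=s^{-1}E[N_i((k+1)s)-N_i(ks)\mid\F_{ks}]$. Then $\sum_ia_{i,k}=1$. By Theorem~\ref{thm:frequency}, $a_{i,k}\geq c_0$ on $\{k<\sigma\}$.

For (i), the Azuma--Hoeffding inequality gives
\[
 P\Bigl(s^{-1}N_i(Ns)\leq\sum_{k<N}a_{i,k}-\tfrac12c_0N\Bigr)\leq e^{-c_0^2N/8}.
\]
Together with~\eqref{eq:sigma}, this yields $P(N_i(n)<c_0n/4)\leq n^{-2}+e^{-c_0^2N/8}$. The right-hand side is summable in $n$, so the Borel--Cantelli lemma applies.

For (ii), put $\Gamma_i':=(1-mc_0)\Gamma_i+c_0\sum_j\Gamma_j$. These matrices are positive definite, and at most $d-1$ of them are different. Let $\mathcal C$ be their convex hull, which does not depend on $n$. By Eq.~\eqref{eq:cov}, on $\{k<\sigma\}$ the conditional covariance of $X_{(k+1)s}-X_{ks}$ is
\[
 s\sum_ia_{i,k}\Gamma_i=s\sum_i\frac{a_{i,k}-c_0}{1-mc_0}\,\Gamma_i'\in s\mathcal C.
\]
So $(X_{ks})_k$ is compatible up to $\sigma$ with the credal set of Proposition~\ref{prop:return}.

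Let $r:=2\epsilon\sqrt n$ and $\rho:=2\sqrt{\epsilon n}\geq r$. As $\epsilon\sqrt n\geq n^{1/4}$, we have $r\geq Cs^2$ and $r\geq\epsilon\sqrt n+bs$. Let $k_0$ be the first $k$ with $|X_{ks}|>\rho$. Stopping the submartingale $|X_t|^2-ct$ at time $(k_0\wedge N)s$ gives
\[
 P(k_0>N)\leq\frac{(\rho+bs)^2}{cNs}\leq C\epsilon.
\]
Suppose that $k_0\leq N$, that $\sigma s>2n$, and that $|X_t|\leq\epsilon\sqrt n$ for some $t\in[n,2n]$. Then $k:=\lfloor t/s\rfloor$ satisfies $k_0\leq k<\sigma$ and $|X_{ks}|\leq r$. By Proposition~\ref{prop:return}, applied from the stopping time $k_0$ onwards, this has probability at most $C(r/\rho)^\alpha=C\epsilon^{\alpha/2}$. The probability in (ii) is therefore at most $n^{-2}+C\epsilon+C\epsilon^{\alpha/2}\leq C\epsilon^{\alpha/2}$.

For (iii), apply this last bound with $n=2^j$ and $\epsilon=j^{-4/\alpha}$, for large $j$. The resulting probabilities are at most $Cj^{-2}$, and the Borel--Cantelli lemma completes the proof.
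\end{proof}

\end{document}
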